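# "Life after death" in the Euler equations: no inviscid limit after blowup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a continuously differentiable, finite-energy velocity field on $\mathbb R^3$ for which the vanishing viscosity limit exists up to the blowup time of the Euler solution, and does not exist on any longer time interval. There is no force, boundary or noise, and the datum does not depend on the viscosity $\nu$. The Navier–Stokes solutions are unique and globally smooth. After blowup, fixed linear observables of these solutions rotate with a phase that is, to leading order, proportional to $\log\nu$. Their subsequential limits form a continuum of energy-conserving Euler flows. The mechanism has two stages. Before blowup, the viscous error travels inward along a chain of unstable vortex rings until it destroys one of them. The orientation of that ring is then transmitted outward to scales independent of $\nu$.

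## 1. Introduction

An ideal flow is determined by its initial state as long as its velocity is Lipschitz, and during that time it is the limit of viscous flows. For the Burgers equation the second statement survives blowup, since viscous solutions converge for all times to the entropy solution. Drivas and Mailybaev [DM] ask whether vanishing viscosity can similarly select a continuation for the three-dimensional incompressible Euler equations.

They study the question for ordinary differential equations with a point singularity. When the renormalized dynamics has a limit cycle, the continuation carries a phase proportional to $\log\nu$, and the regularized solutions have no limit. Such behavior was seen numerically in a shell model [M], and chaotic attractors lead to random continuations [DMR]. Here we prove that this failure of selection occurs for the Euler and Navier–Stokes equations themselves.

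Euler blowup is now known for $C^{1,\alpha}$ data [E, CMZ], for every $\alpha<1/3$ [S, Ch, SWZZ, BC], and for smooth data [O, ABCo]. Separately, non-uniqueness is known for planar flows with unbounded vorticity. Vishik [V] proved it with a force, and the force was removed by Choi [C], Hou, Qin, Song and Zhang [HQSZ], and Coiculescu [Co]. Non-unique inviscid limits with a force and $\nu$-dependent data appear in [ACM]. The closest statement to ours is in the manuscript [H], which we know through the accounts in [C, HQSZ]. It claims two inviscid limit points for one planar datum with $L^p$ vorticity. In all these planar results the datum is already singular, as Yudovich's theorem requires. They leave open whether viscosity selects a continuation past a singularity that a classical solution forms by itself.

We borrow several ideas. Building a blowup backward in time from widely separated vortices is due to Córdoba, Martínez-Zoroa and Zheng [CMZ]. An outward cascade of instabilities about a topologically tuned reference flow is the mechanism of [C, HQSZ]. Two-layer unstable vortices come from [F, CFMS], and unstable planar vortices were bent into thin rings in [ABC].

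The new difficulty is that the unstable vortices must be created by stretching, with viscosity acting throughout. Section 2 states the theorem and prepares a planar vortex. Section 3 constructs a blowup in which infinitely many copies of it stay nearly circular while they are stretched. Section 4 follows the viscous error inward, with a lower bound and control of its phase. Section 5 follows it outward, and Section 6 completes the proof.

## 2. Flows with an isolated non-Lipschitz singularity

Let $u^\nu$ solve
$$\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \nabla\cdot u^\nu=0,\qquad u^\nu(t_0)=u_0$$
on $\mathbb R^3$. For axisymmetric $u_0\in H^2$ without swirl, the solution is global, unique and smooth for $t>t_0$ [LMNP]. We place the blowup at $t=0$.

**Theorem 1.** *There are $t_0<0$ and a divergence-free $u_0\in C^1\cap H^2(\mathbb R^3)$, axisymmetric without swirl, with compactly supported vorticity and*
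$$|\nabla u_0(x)-\nabla u_0(x')|\le C\exp\big(-c\,|\log|x-x'||^{1/2}\big)\qquad(|x-x'|\le1),$$
*such that the following hold.*

*(a) The Euler solution $u$ is $C^1$ on $[t_0,0)$, and $\|\operatorname{curl}u(t)\|_\infty\to\infty$ as $t\nearrow0$. As $\nu\to0$, $u^\nu\to u$ in $C([t_0,0];L^2)$.*

*(b) There are times $\hat t_k\searrow0$ at which $u^\nu(\hat t_k)$ has no distributional limit. More precisely, there are test fields $g_k\in C_c^\infty(\mathbb R^3;\mathbb C^3)$, numbers $b_k\in\mathbb C$, $c_k>0$, $c_*\ne0$, and intervals $\mathcal N_K=[\nu_K,\nu_Ke^{K^3}]$ tending to $0$, with this property. For each $k$ and all large $K$, the function*
$$\Phi_k(\nu)=\int u^\nu(\hat t_k)\cdot g_k\,dx-b_k$$
*satisfies on $\mathcal N_K$, for one choice of sign and a continuous branch of the argument,*
$$|\Phi_k(\nu)|\ge c_k,\qquad \arg\Phi_k(\nu)=\pm c_*\log\nu+O(K^2).$$

*(c) For every $T>0$, the family $\{u^\nu\}_{\nu\le1}$ is precompact in $C([t_0,T];L^2)$. Its limit points as $\nu\to0$ are bounded, energy-conserving Euler solutions in $L^\infty_tH^1_x$, and there is a continuum of them.*

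Thus $\Phi_k$ winds around the origin of order $K^3$ times as $\nu$ crosses $\mathcal N_K$.

### 2.1. Axisymmetric flows

All flows are axisymmetric without swirl and symmetric under $z\mapsto-z$. They are described by $\omega=\partial_ru_z-\partial_zu_r$ on the quadrant $\{x=(r,z):r,z>0\}$. The function $\xi=\omega/r$ solves
$$\partial_t\xi+u\cdot\nabla\xi=\nu\Delta_*\xi,\qquad \Delta_*=\partial_r^2+\tfrac3r\partial_r+\partial_z^2. \tag{1}$$
Norms of $u,\omega,\xi$ are taken over $\mathbb R^3$. Write $u_\chi=r^{-1}(\partial_z\chi,-\partial_r\chi)$. Then $u=u_\psi$ with $\psi=\int G(x,x')\omega(x')\,dr'dz'$.

Put $P=r^2z$ and $P_*=\frac32P|x|^{-5}$. The explicit Green function [GS], made odd in $z$, satisfies
$$G=P(x)P(x')H(x,x'),\qquad H(0,x')=\tfrac32|x'|^{-5}, \tag{2}$$
where $H$ is symmetric, homogeneous of degree $-5$, and smooth off the diagonal in the closed quadrant. Near the diagonal in the open quadrant,
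$$G=-\tfrac1{2\pi}\sqrt{rr'}\,(1+G_1)\log|x-x'|+G_2,\qquad G_1=O(|x-x'|^2), \tag{3}$$
with $G_1,G_2$ smooth.

By (2), vorticity acts on much smaller scales as the strain $\sigma u_P=\sigma(r,-2z)$, and on much larger scales as the field $Ju_{P_*}$, where
$$\sigma=\int P_*\,\omega\,drdz,\qquad J=\int P\,\omega\,drdz .$$
Let $S^\circ$ denote the traceless symmetric part of a $2\times2$ matrix $S$. At $(1,0)$ one has $\nabla u_{P_*}=\operatorname{diag}(-6,\frac92)$. Fix $z_*>0$ so small that $(\nabla u_{P_*})^\circ\neq0$ on the cone $z\le10z_*r$.

The kernel of $\omega\mapsto u$ is $O(|x-x'|^{-1})$ [GS], and $|u_r/r|\lesssim|\cdot|^{-2}*|\xi|$ on $\mathbb R^3$ [SY]. Hence, if $\operatorname{supp}\xi$ has volume $\mathcal V$ and lies in $\{r\le r_1,\ |x|\le d\}$, then
$$|u_r/r|+|u|/r_1\lesssim\|\xi\|_\infty\min(r_1,\mathcal V^{1/3}),\qquad |u|\lesssim d^{4/5}\|\xi\|_{5/2}. \tag{4}$$

The norms $\|\xi\|_q$ do not increase, and $\frac d{dt}\|\omega\|_q\le\|u\|_\infty\|\xi\|_q$. If $\xi\in L^1\cap L^{5/2}$, the kernel bound and Hölder's inequality give $\|u\|_\infty\lesssim\|\omega\|_{5/2}^{1/2}$. For compactly supported data in this class, therefore,
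$$\|u\|_\infty+\|\omega\|_2+\|\omega\|_{5/2}\le C_T\quad\text{on }[t_0,T],\text{ uniformly in }\nu\ge0. \tag{5}$$

### 2.2. An unstable planar vortex

In this subsection $y=re^{i\vartheta}\in\mathbb R^2$. Let $\mathcal K=\nabla^\perp\Delta^{-1}$, and let $\|\cdot\|$ be the $L^2$ norm. For a radial vorticity $\Omega=\Theta(|y|^2/2)$, write $V=\mathcal K\Omega=\alpha(r)y^\perp$. The linearized Euler operator on $L^2(B_4)$ is
$$\mathcal L\zeta=-V\cdot\nabla\zeta-\mathcal K\zeta\cdot\nabla\Omega .$$
On perturbations $\zeta=\Theta'\pi$ it conserves Arnold's form [AK]
$$\mathcal H(\pi)=\int(\tfrac13-\alpha)\Theta'\pi^2+\int\zeta\,\Delta^{-1}\zeta .$$

**Proposition 1.** *There is a smooth radial $\Omega$, supported in $B_2$, with $\alpha>0$ and with $\nabla\Omega$ supported in two thin layers about $r=1$ and $r=\sqrt3$, such that:*

*(a) The spectrum of $\mathcal L$ off the imaginary axis consists of simple eigenvalues $\pm\lambda,\pm\bar\lambda$, where $\lambda=\lambda_1+i\lambda_2$, $\lambda_1>0$, $\lambda_2\ne0$. The unstable projection of a real $\zeta$ is $\operatorname{Re}(Z(\zeta)\varphi)$, with $\varphi\propto e^{2i\vartheta}$ and $Z$ given by a smooth function. We write $Z^-$ for the analogous stable coordinate.*

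*(b) $\int(y_1-iy_2)^2\varphi\ne0$, and $Z(Sy\cdot\nabla\Omega)\neq0$ for each real $S=S^\circ\ne0$.*

*(c) $\mathcal H(\pi)\gtrsim\|\pi\|_*^2:=\int|\Theta'|\pi^2$ whenever $Z$, $Z^-$, $\int y\zeta$ and the integrals of $\zeta$ over the two layers all vanish.*

*(d) The operator $\pi\mapsto V\cdot\nabla\pi+\mathcal K(\Theta'\pi)\cdot y$ is invertible on each angular mode $|j|\ge2$. Let $\Omega_1$ be the steady linear response to the strain $(y_1,-y_2)$, and let $V_1=(y_1,-y_2)+\mathcal K\Omega_1$. Then*
$$F_1:=V\cdot\nabla\Delta\Omega_1+V_1\cdot\nabla\Delta\Omega\quad\text{satisfies}\quad Z(F_1)\ne0 .$$

The last property will ensure that viscosity excites the instability of a strained vortex.

*Proof.* Take a radial mollification of $3\cdot1_{r<1}-(1-2\alpha_2)1_{r<\sqrt3}$. We choose $\alpha_2>0$ small, and then the mollification width much smaller. For the step profile, $\alpha(1)=1+\alpha_2$ and $\alpha(\sqrt3)=\alpha_2$.

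Eigenfunctions $\Omega'\eta\,e^{ij\vartheta}$ with eigenvalue $-ijc$ correspond to solutions of Rayleigh's equation
$$\big(r^3(\alpha-c)^2\eta'\big)'=(j^2-1)\,r(\alpha-c)^2\eta,\qquad \eta=r^{j-1}\text{ near }0, \tag{6}$$
for which the stream function $r(\alpha-c)\eta$ decays at infinity. Where $\alpha\ne c$, solutions depend continuously in $C^1$ on $\alpha\in C^0$.

For the step profile with $\alpha_2=0$ and $j=2$, the numbers $2c$ are the eigenvalues $\frac12\pm\frac i{2\sqrt3}$ of the two-interface matrix
$$\begin{pmatrix}1/2&-1/2\\ 1/6&1/2\end{pmatrix}.$$
These simple roots persist, which gives the four eigenvalues in (a). If $\eta_*$ is the unstable solution, then $\varphi=\Omega'\eta_*e^{2i\vartheta}$, and the adjoint eigenfunction is $r\eta_*e^{-2i\vartheta}$. Both quantities in (b) are nonzero multiples of $\int\Omega'\eta_*r^3dr$. This integral is proportional to the exterior stream function, which is nonzero by uniqueness for (6).

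For (c), consider mode $j\ge1$ and put $g=\Omega'\pi$. Up to a positive factor,
$$\mathcal H=\int(\tfrac13-\alpha)\Omega'|\pi|^2dr-\frac1{2j}\iint(r_</r_>)^jg\bar g\,drdr'.$$
The first term is comparable to $\|\pi\|_*^2$. It is at least $(\frac29-o(1))g_1^2+(\frac13-o(1))g_2^2$, where $g_1,g_2$ are the $L^1$ norms of $g$ on the layers. For $j\ge3$ the second term is at most $(\frac16+o(1))(g_1^2+g_2^2+2\cdot3^{-3/2}g_1g_2)$, which is strictly smaller.

For $j\le2$, the nonlocal term depends, up to $o(\|\pi\|_*^2)$, only on the two layer integrals of $g$. For $j=0,2$ the constraints make these integrals $o(\|\pi\|_*)$. For $j=1$ they make them proportional to $(\sqrt3,-1)$, up to the same error. The reduced form on that vector is
$$\tfrac23+\alpha_2+\frac{1/3-\alpha_2}{1-2\alpha_2}-1=\tfrac23\alpha_2+O(\alpha_2^2)>0 .$$
This proves (c). Since $\mathcal L$ is a compact perturbation of a skew-adjoint operator, any further spectrum off the axis would give an eigenfunction that satisfies the constraints and has $\mathcal H=0$. So (a) follows.

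For $c=0$ and $j\ge2$, the solution $\eta$ of (6) is increasing, so it is not an eigenfunction. The Fredholm alternative gives the invertibility in (d). For $j=2$, $\Omega_1$ is a nonzero multiple of $\Omega'\eta\sin2\vartheta$. Thus $F_1$ is a nonzero multiple of
$$\alpha\big[2\eta'\Omega''+(\eta''+\eta'/r-3\eta/r^2)\Omega'\big]\cos2\vartheta .$$
An integration by parts and (6) show that $Z(F_1)$ is a nonzero multiple of
$$\int\Omega'\alpha\,(r^2\eta_*'\eta'+3\eta_*\eta)\,dr .$$
Evaluate this for the step profile and let $\alpha_2\to0$. On $[1,\sqrt3]$ we have $\alpha\simeq\alpha_2+\sqrt3-r$, so (6) gives $\alpha^2\eta'\simeq1$ and $\alpha\eta=O(1)$. All terms stay bounded except $\alpha\eta'\eta_*'$ at $r=\sqrt3$. That term has size $1/\alpha_2$, because in the limit $\eta_*$ is a nonzero multiple of $r^{-3}$ outside the vortex. ∎

Put $\gamma=\lambda_1/10$. For a function on an interval starting at $0$, write $\hat f(s)=\sup_{s'\le s}e^{\gamma(s-s')}\|f(s')\|$.

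**Lemma 1.** *Let $\zeta$ be compactly supported in $B_4$ and solve*
$$\partial_s\zeta+v\cdot\nabla\zeta+\mathcal K\zeta\cdot\nabla\Omega=\tilde\nu\tilde\Delta\zeta+f .$$
*Here $\operatorname{div}v=0$, $\tilde\Delta$ is a dissipative second-order operator with bounded smooth coefficients, and $\|v-V\|_\infty+\tilde\nu\le\eta(s)$ with $\eta$ small. Then $Z=Z(\zeta)$ satisfies*
$$Z'=\lambda Z+Z(f)+O(\eta\|\zeta\|),\qquad\|\zeta(s)\|\lesssim e^{\gamma s}\|\zeta(0)\|+\hat Z(s)+\hat f(s). \tag{7}$$
*Suppose also that $\|f\|\lesssim\eta\hat\zeta+F$ and $\int\eta\,ds\lesssim1$. Then:*

*(i) $\|\zeta(s)\|\lesssim e^{\lambda_1s}\|\zeta(0)\|+\hat F(s)+\int_0^se^{\lambda_1(s-s')}\hat F\,ds'$.*

*(ii) If $\hat F=o(|Z|)$, the bound $\|\zeta\|\lesssim|Z|$ persists, and $Z'/Z=\lambda+O(\eta+F/|Z|)$. After a bounded time the constant in this bound is independent of the initial one.*

*(iii) If moreover $\eta\to0$ and $s\to\infty$, then $(\zeta-\operatorname{Re}Z\varphi)/|Z|\rightharpoonup0$.*

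*Proof.* Test the equation with smooth solutions of the adjoint of $\partial_s-\mathcal L$. This gives the equation for $Z$. It also gives, for smooth $\chi$ and $0\le h\le h_0$,
$$|\langle\chi,\zeta(s+h)-e^{h\mathcal L}\zeta(s)\rangle|\le C_{\chi,h_0}\big(\sup\eta\,\|\zeta(s)\|+\sup\|f\|\big). \tag{8}$$
The energy inequality is $\frac d{ds}\|\zeta\|\le\|\mathcal K\zeta\cdot\nabla\Omega\|+\|f\|$. The operator on its right is compact, so by (8) we may replace $\zeta(s+h)$ there by $e^{h\mathcal L}\zeta(s)$. The group $e^{h\mathcal L}$ is unitary plus compact, hence $O(e^{\gamma h/2})$ on $\ker Z$. For $\eta$ small depending on $h_0$, we get
$$\|\zeta(s+h_0)\|\le(2+Ce^{\gamma h_0/2})\|\zeta(s)\|+C_{h_0}(|Z(s)|+\sup\|f\|).$$
Fix $h_0$ large and iterate to obtain (7). Parts (i) and (ii) follow by Gronwall's inequality and continuity. Part (iii) follows from (8), letting $h\to\infty$ last. ∎

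**Lemma 2.** *The planar Euler equation has smooth solutions $\varpi_\theta(s)$, $s\in\mathbb R$, which are rotations of one another, with*
$$\varpi_\theta=\Omega+\operatorname{Re}(e^{i\theta+\lambda s}\varphi)+O_{L^2}(e^{2\lambda_1s})\qquad(s\to-\infty).$$
*Any bounded solution that is supported in $B_3$ for $s\ll0$, and has $\|\varpi-\Omega\|=O(e^{\lambda_1s})$ and $e^{-\lambda s}Z\to e^{i\theta}$, equals $\varpi_\theta$. For $R>1$,*
$$\int_{\mathbb R}e^{-\lambda s}\int y_1y_2\,\varpi_\theta(Rs)\,dy\,ds=a_+(R)e^{i\theta}+a_-(R)e^{-i\theta}, \tag{9}$$
*and $|a_+(R)|\ne|a_-(R)|$ outside a discrete subset of $(1,\infty)$.*

We call $R$ *admissible* if $|a_+(R)|\ne|a_-(R)|$.

*Proof.* Solve from $\Omega+\operatorname{Re}(e^{\lambda s_0}\varphi)$ at time $s_0$, and put $\zeta=\varpi-\Omega$. The flow of $V$ is a shear. While $\|\zeta\|_{H^3}$ is small, the transport estimate and interpolation therefore give
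$$\|\zeta(s+h_0)\|_{H^3}\le C(1+h_0)^3\|\zeta(s)\|_{H^3}+C_{h_0}\sup\|\zeta\| .$$
With Lemma 1(ii), this yields $\|\zeta\|_{H^3}\lesssim e^{\lambda_1s}$ up to a fixed time. Let $s_0\to-\infty$ and use Duhamel's formula to get $\varpi_0$.

The difference $\zeta=\varpi-\varpi_\theta$ satisfies Lemma 1 with $F=0$ and $\eta=O(e^{\lambda_1s/2})$. By (7), $\sup_{s\le s_1}e^{-\lambda_1s}\|\zeta\|$ is at most $O(e^{\lambda_1s_1/2})$ times itself. It therefore vanishes for $s_1\ll0$, and Yudovich's theorem gives equality at all times.

The moment $Q(s)=\int(y_1-iy_2)^2\varpi_0$ grows at most polynomially. By Proposition 1(b), $Q=ce^{\lambda s}+O(e^{2\lambda_1s})$ as $s\to-\infty$, with $c\ne0$. Up to constants, $a_+$ and $a_-$ are the transforms of $Q(Rs)$ and $\bar Q(Rs)$, so they are real analytic in $R$. As $R\searrow1$, $a_+$ diverges, while $a_-$ stays bounded because $\lambda_2\ne0$. ∎

## 3. Pre-Blowup Dynamics

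### 3.1. Drivers and rings

Put $\Lambda=e^{32}$. Fix a nonzero bump function $h\ge0$, compactly supported in $\{0<z<r\Lambda^{-3}/2\}$. Take $\delta$ small, $m$ a large integer, $M=(1+\delta)^m$, and an admissible $N\in[M^2,2M^2]$. For $k\ge k_0$ set
$$A_k=N^k,\qquad n_k=(N/M)^k,\qquad\rho_k=n_k^{-B},\qquad\varepsilon_k=n_k^{-E}.$$

**Conventions.** The parameters are chosen in the order $\delta,m,N,p,B,E,k_0$, where $p$ is introduced in §3.2. Constants do not depend on $k_0$, and $o(1)$ refers to $k\to\infty$. In a factor $n^C$, the exponent does not depend on $E$, so such a factor is absorbed by any fixed power of $\varepsilon$. We drop the index $k$ when it is clear.

We prescribe the vorticity at $t=0$, first for finitely many generations, so that the Euler solution is smooth for all times. Generation $k$ consists of $m$ *drivers* followed by one *ring*. These *pieces* are numbered inward by $i$, and a subscript $k$ always refers to the ring of generation $k$. The first piece has scale $1$. A piece in generation $k$ has scale $\ell_i=\varepsilon_k\ell_{i-1}$.

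The drivers have vorticity $a_ih(x/\ell_i)$, with $a_i=(1+\delta)M^{k-1},\dots,(1+\delta)^mM^{k-1}$. For the ring we put $a_i=M^k$.

Let $b$ be the velocity generated by all pieces other than ring $k$. The center $X=(r_X,z_X)$ of the ring solves $\dot X=b(X)$, $X(0)=\ell_k(1,z_*)$. In units where $\ell_k=1$, define
$$y_1=\frac{r^2-r_X^2}{2\rho\sqrt{r_X}},\qquad y_2=\frac{\sqrt{r_X}\,(z-z_X)}\rho,\qquad\xi_k=A_k\varpi_k(y),\qquad W_k=A_kr_X. \tag{10}$$
Note that $\rho^2dy=r\,drdz$. The ring's own time is given by $ds=W_k\,dt$, and we call its unit a *turnover*. For now $\varpi_k(0)$ is any smooth function supported in $B_2$ and bounded by $3$.

Let $\sigma_i$ be the strain generated by piece $i$, and put
$$\Sigma_i=\sum_{j<i}\sigma_j,\qquad L_i(t)=\exp\int_t^0\Sigma_i,\qquad d_i=\ell_iL_i^2 .$$

**Proposition 2.** *For $0<\tau=-t\le\delta M^{1-k_0}$, every particle of piece $i$ satisfies*
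$$\Big|\log\frac{rL_i}{r(0)}\Big|+\Big|\log\frac z{L_i^2z(0)}\Big|\le C\delta . \tag{11}$$
*Moreover $\Sigma_i\ge8/\tau$ once $L_i\ge\Lambda$, and*
$$L_i\ge\Big(\frac{a_i\tau}{C\delta}\Big)^8,\qquad0\le\Sigma_i\le C_\delta\min(a_i,1/\tau). \tag{12}$$
*Here $C$ depends only on $h$ and $z_*$. For $0\le t\le c_\delta/a_i$, the particles of piece $i$ move by $O(a_it\,\ell_i)$, and all later pieces stay in $\{|x|\lesssim\ell_{i+1}\}$.*

*Proof.* Assume (11) with $1/20$ on the right, and $\frac12\le L_{i+1}/L_i\le2$. Piece $i$ then lies in a shell $|x|\simeq d_i$, and these shells are widely separated. Circulation is transported, so a driver has
$$\tfrac12a_if(L_i)\le\sigma_i\le2a_if(L_i),\qquad f(L)=\frac32\int\frac{P\,h\,drdz}{(r^2L^{-2}+z^2L^4)^{5/2}}\simeq L^{-10}.$$
A ring contributes only $O(n\rho^2a_iL_i^{-10})$, which we absorb in the preceding driver.

By the choice of $h$, $f$ increases on $[1,\Lambda]$. Let $l$ be the first index with $L_l(-\tau)\ge\Lambda$. Then $\Sigma_l(-\tau')\le4\Sigma_l(-\tau)$ for $\tau'\le\tau$, so $32\le4\tau\Sigma_l(-\tau)$. This gives $\Sigma_i\ge8/\tau$ for $i\ge l$.

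While $L_i\le\Lambda$ and $a_i\ge2a_1$, we have $\Sigma_i\gtrsim\sum_{j<i}a_j\gtrsim a_i/\delta$. So $L_i$ reaches $\Lambda$ by $\tau=C\delta/a_i$, and the first bound in (12) follows. It is trivial if $a_i<2a_1$. The second bound follows by summing $a_jL_j^{-10}$.

By (4), piece $i$ changes $\log r$ and $\log z$ of its own particles at a rate $O(a_iL_i^{-1/2})$. For a ring this uses $n\min(L^{-1},\rho^{2/3})\le L^{-1/2}$. By (12), the time integral of this rate is $O(\delta)$, and so is $\int|\sigma_i|$. By (2), the other pieces generate $\Sigma_iu_P$ plus errors that carry ratios of scales, and these errors also integrate to $O(\delta)$. For small $\delta$ the assumptions are improved.

For $t\ge0$, assume for each $i$ that the pieces $j\ge i$ lie in a ball of radius $C\ell_i$ until time $2c_\delta/a_i$. By (2) and (4), the velocity in that ball is at most $C_\delta a_i\ell_i$. This improves the assumption if $c_\delta$ is small. ∎

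By (2), $b=\Sigma_ku_P+O(\varepsilon n^C)$ on the shell of ring $k$, with all derivatives, in units $\ell_k=1$. In particular $W_k=(1+o(1))A_k/L_k$.

Choose $c_0=c_0(\delta)$ with $L_k(-c_0M^{-k})\le2$, and set $t_0=-T_{k_0}=-c_0M^{-k_0}$. For $k>k_0$ define $T_k$ by $L_k(-T_k)=\sqrt N$. By (12), $c_0\le M^kT_k\lesssim M^{1/8}$, and
$$\sum_{j\ne k}W_j\le\frac{C_\delta}MW_k\ \text{ on }[-T_k,-\tfrac12c_0M^{-k}],\qquad\sum_{j\ne k,k+1}W_j\le\frac{C_\delta}MW_k\ \text{ on }[-T_k,-T_{k+1}]. \tag{13}$$
So each ring in turn is the fastest.

On the second interval $L_{k+1}$ is bounded. The ratio $R_k=W_{k+1}/W_k$ increases there from below $\frac12$ to above $2$, with $\frac d{dt}\log R_k\simeq M^k$. When $R_k=1$, (12) gives $M^k|t|\le C_\delta M^{-5/8}$, so $L_k\le2$.

### 3.2. Keeping the rings circular

Fix $k$. Put $\mu=\min(M^k,1/|t|)$, $\kappa=\mu/W_k$ and $t_k^+=n_k^{-1/2}M^{-k}$. Then $\kappa\simeq1/n$ for $|t|\lesssim M^{-k}$. At earlier times, $6\le d\log\kappa/d\log\tau\le C_\delta$.

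**Lemma 3.** *Given $p$, if $B$ is large there is a function $\tilde\Sigma$ on $[t_0,t_k^+]$, depending continuously on the solution, with*
$$|\tilde\Sigma-\Sigma_k|\le\rho,\qquad|\partial_t^j\tilde\Sigma|\lesssim\mu^{1+j}\quad(j\le2p).$$

*Proof.* We use the argument for time regularity of flows with bounded vorticity, as in [G]. Consider only the pieces outside ring $k$, as subsets of $\mathbb R^3$. Their particles move by the Biot–Savart integral with vorticity $-\xi\,e_z\times x$. Let $x^{(j)}$ be the $j$-th time derivative of the position, computed formally from this law.

We claim that on piece $i$, $x^{(j)}$ has scaled $C^{1-\theta_j}$ norm $O(d_i\mu^j)$ for a driver, and $O(d_i(\mu+A_l)^j)$ for ring $l$. The exponents $\theta_j>0$ can be taken arbitrarily small.

Differentiate the integral and argue by induction on $j$. Self-interaction gives a kernel of size $|x-x'|^{-2-q}$ times $q$ increments of lower derivatives. Splitting the integral at the scale of the Hölder increment shows that this costs only a bounded multiple of $\theta_j$ in the exponent. Comparing opposite points of the piece shows that horizontal components gain a factor $(r/d_i)^{1-\theta_j}$. Hence each time derivative of a driver's vorticity is $O(a_iL_i^{-1/2})$ times the appropriate power of $\mu$, and likewise for a ring.

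Between distinct pieces the kernel is smooth, and its constant term cancels by central symmetry. Drivers enter with total weight $\sum a_iL_i^{-1/2}\lesssim\mu$. Ring $l$ enters with weight $A_l\rho_l^2$, which absorbs all powers of $A_l$ that occur. This proves the claim.

The formal derivatives of $\Sigma_k$ are therefore $O(\mu^{1+j})$. The omitted pieces add a smooth field of relative size $O(\varepsilon^4)$. By the same estimates, the true derivative of each formal derivative differs from the next one by $O(\varepsilon^4n^C)$. Mollify $\Sigma_k$ on the time scale $\rho^2$. ∎

**Proposition 3.** *There are $\kappa_0>0$ and profiles $\varpi_k(0)$ such that, for every $k$, on the interval $\mathcal J_k=\{t\in[t_0,t_k^+]:\kappa\le\kappa_0\}$,*
$$\varpi_k=\Omega+\kappa_1\Omega_1+O_{H^{10}}(\kappa^2),\qquad\kappa_1=3\Sigma_k/(2W_k). \tag{14}$$
*Moreover $\varpi_k=\Theta(q)$, where $q$ is transported by the flow and $q=|y|^2/2+O_{H^{10}}(\kappa)$ on $\{\frac14\le q\le2\}$.*

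*Proof.* On $\mathcal J_k$, (12) gives $L_k\lesssim n^{8/7}$, so the ring is thin. By (3) and (10), $\partial_s\varpi+v\cdot\nabla\varpi=0$, where
$$v=\mathcal K\varpi+\kappa_1(y_1,-y_2)+O_{H^{10}}(\rho^{1/2}) \tag{15}$$
as long as $\varpi$ is bounded in $H^{10}$ and supported in $B_3$. Within this error we may replace $\Sigma_k$ by $\tilde\Sigma$, and $W_k$ by $A_k\exp\int_0^t\tilde\Sigma$.

*Step 1: an approximate solution.* Say that a function has order $j$ if its $l$-th time derivatives are $O(\kappa^j\mu^l)$, together with their spatial derivatives. Then $\partial_s$ raises the order by one. Integration in $s$ from $t=0$ lowers it from $j+1$ to $j$ when $j\ge1$, by the growth of $\kappa$.

Seek $q_a=|y|^2/2+q_1+\dots+q_p$, where $q_j$ has order $j$ and finitely many even angular modes. The equation at order $j$ determines the nonradial part of $q_j$, by Proposition 1(d). The angular mean of the equation at order $j+1$ determines the $s$-derivative of its radial part, which we set to zero at $t=0$. That radial part appears nowhere else in the mean, because a bracket with a radial function has zero angular mean. For $j=1$ it vanishes.

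With $v_a=\mathcal K\Theta(q_a)+\kappa_1(y_1,-y_2)$, we obtain
$$\partial_sq_a+v_a\cdot\nabla q_a=O(\kappa^{p+1}).$$
The function $q_a(0)$ depends only on finitely many derivatives of $\tilde\Sigma$ at $0$. Take $B$ so large that $\rho^{1/2}\le\kappa^{p+1}$.

*Step 2: tuning.* Let $Z^+=Z$ and $Z^-$ be the hyperbolic coordinates of $\varpi-\Theta(q_a)$, with eigenvalues $\lambda^\pm$. Define $r^\pm=(Z^\pm)'-\lambda^\pm Z^\pm$, and let $\tilde r^\pm$ be its retraction onto the disc of radius $\kappa^{p+1/2}$. Let $s_-<0<s_+$ be the ends of $\mathcal J_k$.

For each ring, the parameters are trial values of the derivatives of $\tilde\Sigma$ at $0$, within the bounds of Lemma 3, and two numbers $|\mathsf z^\pm|\le\kappa(0)^p$. We take $q(0)$ to be the corresponding $q_a(0)$ plus a smooth correction of size $O(|\mathsf z^\pm|)$ with hyperbolic coordinates $\mathsf z^\pm$. We map these parameters to the actual derivatives of $\tilde\Sigma$ and to
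$$-\int_0^{s_\pm}e^{-\lambda^\pm s}\tilde r^\pm\,ds .$$
Taken over all rings, this is a continuous self-map of a compact convex set. Choose a fixed point. As long as $\tilde r^\pm=r^\pm$ between $0$ and $s$,
$$|Z^\pm(s)|=\Big|\int_s^{s_\pm}e^{\lambda^\pm(s-s')}\tilde r^\pm ds'\Big|\lesssim\kappa^{p+1/2}. \tag{16}$$

*Step 3: stability.* Starting from $t=0$ in either direction, assume that $\tilde r^\pm=r^\pm$ and that $\pi=q-q_a$ has $H^{10}$ norm at most $\kappa^{2p/3}$ on $\{\frac14\le q\le2\}$. With $\zeta=\Theta'(q_a)\pi$,
$$\partial_s\pi+v_a\cdot\nabla\pi+\mathcal K\zeta\cdot\nabla q_a=O(\kappa^{p+1}).$$
Define $\mathcal H$ and $\|\cdot\|_*$ with $\alpha$ and $\Theta'$ regarded as functions of $q_a$. Up to the forcing, $\mathcal H'$ is the sum of
$$2\int(\alpha-\tfrac13)\zeta\,\mathcal K\zeta\cdot\nabla q_a\quad\text{and}\quad2\int\zeta\,v_a\cdot\nabla\Delta^{-1}\zeta .$$
This sum vanishes for the circular vortex, so it is $O(\kappa\|\pi\|_*^2)$. The layer integrals and $\int y\zeta$ have derivatives $O(\kappa\|\pi\|_*+\kappa^{p+1})$, and $r^\pm$ obeys the same bound.

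Let $\mathcal E$ be $\mathcal H$ plus a large multiple of the squares of these integrals. Straighten the level sets of $q_a$ by a map close to the identity. Proposition 1(c) and (16) then give $\|\pi\|_*^2\lesssim\mathcal E+\kappa^{2p}$. Hence
$$|d\mathcal E/dt|\le C\mu|\mathcal E|+C_p\,\mu\kappa^{2p},$$
where $C$ is independent of $p$ once $\kappa_0$ is small. For $p$ large, $\kappa^{2p}$ grows backward in time faster than $\tau^C$. So $\|\pi\|_*\lesssim\kappa^p$ and $|r^\pm|\lesssim\kappa^{p+1}$.

The flow of $v$ preserves area and $q$, and $|\nabla q|\simeq1$. Its differential is therefore triangular, with unit diagonal, in the frame $(\nabla^\perp q,\nabla q/|\nabla q|^2)$. It grows at most linearly in $s$, and its higher derivatives grow polynomially. Beyond a time $t'$, only $O(1/\kappa(t'))$ turnovers remain. Since $\mathcal K$ gains a derivative, induction on the order of differentiation gives $\|\pi\|_{H^{10}}\lesssim\kappa^{p-C}$, with $C$ independent of $p$. Both assumptions are improved for $p$ large and $\kappa_0$ small. ∎

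### 3.3. The blowup solution

Consider a driver of generation $k$, or ring $k$ before $\mathcal J_k$. By (11) and (12), $L_i\le n^C$, and the amplitude bound $a_i/L_i$ (respectively $A_k/L_k$) has bounded time integral. The norm $\|\nabla u_i\|_\infty$ is at most a constant times this amplitude times $\log(n+\|\nabla\xi_i\|_\infty)$, in units $\ell_i=1$. Gronwall's inequality for the logarithm, followed by the usual higher-order transport estimates, gives
$$\|\xi_i\|_{C^2}\le n_k^C\quad\text{on }[t_0,t_k^+],\text{ in units }\ell_i=1. \tag{17}$$
The same bound holds for a transported cutoff function of $q$.

During $\mathcal J_k$, a ring has $\|\nabla u_k\|_\infty\lesssim W_k$ with an absolute constant. At times $t\simeq-M^{-k}$, the drivers and the rings not yet in their intervals $\mathcal J_l$ contribute in total $O(k^2M^k)=o(A_k)$ to $\|\nabla u\|_\infty$.

Now let the number of generations tend to infinity. The sum $\sum_i\|\xi_i\|_{L^1\cap L^{5/2}}$ is bounded. By (5), a subsequence converges to an Euler solution $u$ with all the bounds above.

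For fixed $t<0$, generation $k$ has vorticity $O((N/M^8)^k)$ and vorticity gradient at most $e^{Ck^2}$. So $\omega$, and hence $\nabla u$, has the modulus of continuity stated in Theorem 1. Also $\|\nabla\omega_i\|_2\le n^C\ell_i^{1/2}$, so $u(t)\in H^2$. Since $\omega(0)$ is unbounded, $u$ blows up at $t=0$. We set $u_0=u(t_0)$.

## 4. $\nu$–Regularization

Let $W_{\max}=\max_kW_k$ and $\Xi(t)=\nu\exp(\lambda_1\int_{t_0}^tW_{\max})$.

Fix a large $K$. Choose $t_*\in[-c_0M^{-K},-\frac23c_0M^{-K}]$ so that all the ratios $R_k(t_*)$, $k<K$, stay a fixed distance from the inadmissible values. This can be done uniformly in $K$. Indeed, the ratios lie in $[N/3,2N]$, which contains finitely many inadmissible values. They are close to $N$ when $K-k$ is large. The remaining ones, boundedly many, are monotone in $M^Kt_*$ with derivatives bounded below.

Define
$$\nu_K=\exp\Big(-\lambda_1\int_{t_0}^{t_*}W_{\max}\,dt\Big),$$
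and let $\nu\in\mathcal N_K$. Then $\log(1/\nu)\simeq n_K$, so $e^{CK^2}=\nu^{-o(1)}$.

### 4.1. Confinement

Split $\xi^\nu$ into pieces by solving (1) with velocity $u^\nu$ for each piece of the datum. When we work with rings $k$ and $k+1$, everything inside ring $k+1$ is treated as a single piece, the *core*. Define $X_k^\nu$ and $\varpi_k^\nu$ by (10), with $X_k^\nu(t_0)=X_k(t_0)$. For any quantity write $\delta f=f^\nu-f$.

For $0\le f\le1$ with $\|f\|_{C^2}\le e^{CK^2}$ and $a=\nu^{-1/5}$, equation (1) gives
$$\frac d{dt}\int|\xi_i^\nu|e^{af}\le\big(a\sup(\partial_t+u^\nu\cdot\nabla)f+1\big)\int|\xi^\nu_i|e^{af}.$$
So a piece is confined by any such barrier that its velocity cannot cross, up to mass $e^{-ca}$. We use the following barriers.

- **Individual pieces.** Use a slightly enlarged box (11). The proof of Proposition 2 applies as long as $\int|\delta\Sigma_i|\,dt$ is small.
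- **The core.** Use a ball whose radius $d_i(t)$ starts at $n^C$ times the largest scale of the core and grows at the relative rate $C\mu$. It remains below $n^C\varepsilon\,\ell_{k+1}$. By (2) and (4), no smallness of $\delta u$ is needed.
- **Rings.** Use the transported cutoff of $q$, which confines the ring to $|y|\le2$ up to a small error.

We will find $\|\delta u\|_2\le e^{-K^{7/2}}$ until $K^4$ turnovers of ring $K$ before $t_*$. By interpolation with (5), this justifies the first and third barriers up to that time.

The remaining times used at step $k$ span $o(M^{-k})$, so the boxes stay valid. For the rings we then use discs in $y$. Their radii grow at the rate $\|v^\nu-V\|_\infty$, where $v^\nu$ is the velocity in these coordinates. This keeps a ring in $B_3$ until it breaks up, and gives linear growth afterward.

Confinement is one of the assumptions in each continuity argument below. We cut the pieces off outside these regions. By interpolation and interior parabolic estimates, the resulting errors are $O(\nu^{10})$, and we omit them.

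### 4.2. Equations for the difference

Let $e_i=\|\delta u_i\|_2$ and $\beta_{ij}=\min(d_i/d_j,d_j/d_i)^{5/2}$. On shell $i$ we measure a smooth velocity field by its scaled $C^3$ norm divided by $d_i$. By (2), $\delta u_j$ has size $O(\beta_{ij}e_jd_i^{-5/2})$ there. We claim that
$$\dot e_i\lesssim\mathrm{Lip}_i\,e_i+\|\omega_i^\nu\|_\infty\sum_{j\ne i}\beta_{ij}e_j+\nu n^Cd_i^{1/2}, \tag{18}$$
where $\mathrm{Lip}_i$ is $\|\nabla u_i\|_\infty$ plus the size of $u-u_i$ on the shell.

To see this, pair the equation for $\delta\omega_i$ with its vector potential. Transport by $u$ contributes $\int\delta u_i\otimes\delta u_i:\nabla\tilde u$, where $\tilde u$ is $u_i$ plus a divergence-free cutoff of $u-u_i$. In the term $(\omega_i^\nu\times\delta u)\cdot\delta u_i$, the part $\delta u_i$ of $\delta u$ drops out. The viscous term is bounded by (17). For the core, $\|\omega_i^\nu\|_\infty$ is replaced by $d_i^{-3/2}\|\omega_i^\nu\|_2\le1$. The core also satisfies $e_i\le n^Cd_i^{5/2}$ a priori. Cutting off to a shell shows that $e_i\lesssim\|\delta u\|_2$.

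For ring $k$, put
$$\zeta_k=\delta\varpi_k,\qquad Z_k=Z(\zeta_k),\qquad D_k=\|\zeta_k\|+|\delta X_k|/\ell_k .$$
Let $U_k$ be the size of $\delta b$ on its shell, and define
$$\bar U_k=d_k^{-5/2}\sum_{i\ne k}\beta_{ik}e_i\gtrsim U_k,\qquad Y_k=d_k^{-5/2}\sum_{i\ne k}e_i/\beta_{ik}.$$

The next estimates concern times when $L_k$ is bounded, so that $\kappa\simeq1/n$. The $L^2$ estimate for $\delta\xi_k$ and (17) give
$$e_k\le n^C\ell_k^{5/2}D_k,\qquad D_k(t)\le n^C\sup_{[t_0,t]}\big(\ell_k^{-5/2}e_k+\bar U_k+\nu\ell_k^{-2}\big). \tag{19}$$

Since $\beta_{ij}\beta_{jl}\le\beta_{il}$, inequality (18) can be summed with either set of weights. On the first interval in (13), the resulting growth rate is below $\gamma W_k/2$ if $M$ is large. In the time $s$ of ring $k$, started at any point,
$$\bar U_k\lesssim e^{\gamma s}\big(\bar U_k(0)+\varepsilon\nu\ell_k^{-2}\big)+\varepsilon^3\hat D_k,\qquad Y_k\lesssim e^{\gamma s}\big(Y_k(0)+\nu e^{Ck^2}\big)+n^C\hat D_k. \tag{20}$$

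Subtracting the equations for the two rings, in units $\ell_k=1$, gives
$$\begin{aligned}\partial_s\zeta+v^\nu\cdot\nabla\zeta+\mathcal K\zeta\cdot\nabla\varpi={}&\tilde\nu\tilde\Delta(\zeta+\varpi)-W^{-1}(\nabla\delta b(X))^\circ y\cdot\nabla\Omega\\&+O\big(\rho^{1/2}\|\zeta\|+\kappa|\delta X|+\kappa U/W\big),\\ |\delta X'|\lesssim{}&U/W+\kappa|\delta X|.\end{aligned} \tag{21}$$
Here $\tilde\nu=\nu/(A_k\rho^2\ell_k^2)$ is constant, and $\tilde\Delta=\Delta+O(\rho)$ is dissipative. The mismatch $W^\nu/W-1=O(\delta X)$ multiplies $\mathcal K\varpi\cdot\nabla\varpi=O(\kappa)$, which explains the factor $\kappa$ in front of $\delta X$. By (14) and the boundedness of $\varpi^\nu$, Lemma 1 applies with $\eta\simeq\kappa+D_k^{1/2}$.

Finally we compute the field that a ring emits. For $\chi=P$ or $P_*$, let $I_\chi=\int\chi\,\omega_k\,drdz$. The self-interaction in $\dot I_\chi$ has the symmetrized kernel $-\frac12[\nabla_xG\cdot u_\chi(x)+\nabla_{x'}G\cdot u_\chi(x')]$. Expand it by (3). The constant term drops out of the difference because $\int\zeta=0$. With $w=y-y'$, we obtain
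$$\frac{\delta I_\chi'}{A_k\rho^4}=\frac1{4\pi}\iint\Big[\frac{w\cdot\nabla u_\chi(X)w}{|w|^2}+\frac{u_{\chi,r}(X)}{r_X}\log|w|\Big](\varpi^\nu+\varpi)(y')\,\zeta(y)\,dydy'+\mathcal R. \tag{22}$$
Taylor expansion of the external term $\int\omega_k\,b\cdot\nabla\chi$ gives
$$|\mathcal R|\lesssim\kappa(\|\zeta\|+|\mathsf p|/\rho)+n^C(|\delta X|+U+\tilde\nu),\qquad\mathsf p=\int y\zeta .$$
Planar self-interaction conserves $\int y\varpi$, so
$$|\mathsf p'|\lesssim\kappa|\mathsf p|+\rho|\log\rho|\,\|\zeta\|+n^C(|\delta X|+U+\tilde\nu).$$
Thus $\mathsf p$ costs only a logarithm in $\mathcal R$, and the factor $\kappa$ absorbs it. If the support has radius $r_1>4$, these bounds acquire a fixed power of $r_1$.

### 4.3. The inward cascade

**Proposition 4.** *For $k_0<k\le K$, at time $t=-T_k$,*
$$\log Z_k=\log\nu+\lambda\int_{t_0}^tW_{\max}+O(k^2),\qquad D_k\lesssim|Z_k|,\qquad Y_k+D_{k+1}\le n^C|Z_k|. \tag{23}$$
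*The branch of the logarithm is continuous in $\nu$. Moreover $\|\delta u(t')\|_2\le e^{Ck^2}\Xi(t')$ for $t'\le t$.*

*Proof.* *Step 1: viscosity excites the first ring.* Take $k=k_0$, with $s=0$ at $t_0$, and put $\zeta^\sharp=\zeta-\tilde\nu s\Delta\varpi$. Note that $\mathcal K\Delta\varpi\cdot\nabla\varpi=0$. By (14) and (15),
$$\partial_s\Delta\varpi+v\cdot\nabla\Delta\varpi=\kappa_1F_1+O(\kappa^2).$$
By (20) and (21), $\zeta^\sharp$ satisfies the equation of Lemma 1 with zero data and
$$f=-\tilde\nu\kappa_1(t_0)\,sF_1+O(\kappa^2\tilde\nu e^{\gamma s}+\kappa\hat\zeta^\sharp).$$
Since $\kappa_1\simeq\kappa$, at $s=n^{2/3}$ we get
$$Z_k=-\tilde\nu\kappa_1(t_0)\lambda^{-2}Z(F_1)\,e^{\lambda s}(1+o(1)).$$
This is nonzero by Proposition 1(d). By (19) and (20), (23) holds at that time, which we use in place of $-T_{k_0}$.

*Step 2: upper bounds.* Assume (23), and work on $[-T_k,-T_{k+1}]$. Now $\nu\le e^{-\sqrt n}|Z_k|$, so the viscous source terms are negligible. So are the nonlinear terms, since $\Xi\le e^{-cn_K}$.

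Let $s$ be the time of ring $k$, with $s=0$ where $R:=R_k=1$. Let $\bar Z(s)$ be the multiple of $e^{\lambda_1s}$ that equals $|Z_k|$ initially, and put
$$\bar\Xi(s)=\bar Z(0)\exp\Big(\lambda_1\int_0^s\max(1,R)\Big).$$
Consider these four quantities, in this order:

1. $D_k$;
2. the part of $Y_k$ coming from pieces outside ring $k+1$;
3. $D_{k+1}$;
4. the part of $Y_k$ coming from the core.

By (13), (18) and Lemma 1(i), each of them responds to a source of size $\bar\Xi$ with at most $n^C\bar\Xi$. By (18) and (21), each drives the later ones with a coefficient at most $n^C$, and the earlier ones with a coefficient at most $\varepsilon^3$. Hence all four are at most $n^C\bar\Xi$. It follows that
$$U_k\le\varepsilon^2\bar\Xi,\qquad D_k\lesssim\bar Z+\varepsilon\bar\Xi .$$
Fix a large constant $h_1$. For $s\le h_1\sqrt n$ we have $\bar\Xi\lesssim\bar Z$. Lemma 1(ii) then gives $Z_k'/Z_k=\lambda+O(\kappa)$ and $|Z_k|\simeq\bar Z$.

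*Step 3: the strain on ring $k+1$.* Integrate (22) with $\chi=P_*$. After the first $\sqrt n$ turnovers the initial values are negligible, and
$$|\delta\sigma_k|\lesssim A_k\rho_k^4\bar Z+\varepsilon^{1/2}\bar\Xi .$$
For $|s|\le h_1\sqrt n$, Lemma 1(iii) gives the sharper formula
$$\delta\sigma_k=A_k\rho_k^4\big(\operatorname{Re}(\mathsf bZ_k)+o(|Z_k|)\big),\qquad|\mathsf b|\simeq1 .$$
To see that $\mathsf b\ne0$, note that the radial part of the kernel in (22) annihilates the pair $(\Omega,\varphi)$. The rest is computed from the identity
$$\frac1{2\pi}\iint\frac{w_1^2-w_2^2}{|w|^2}\,\Omega(y')\varphi(y)\,dydy'=\int y_1y_2\,\mathcal L\varphi=\lambda\int y_1y_2\,\varphi\neq0$$
and its rotations. Finally $(\nabla u_{P_*}(X_k))^\circ\ne0$, because $L_k\le2$.

On the drivers between the two rings, ring $k$ acts as $\delta\sigma_ku_P+O(\varepsilon n^CD_k)$. Use this field in the proof of (18). The drivers have vorticity $O(\kappa W_k)$, so their response is smaller by a factor $O(\kappa)$. Therefore, on the shell of ring $k+1$,
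$$\delta b=\delta\sigma_ku_P+O(\kappa A_k\rho_k^4\bar Z+\varepsilon^{1/3}\bar\Xi).$$

*Step 4: passage through resonance.* We have $R'\simeq1/n$. Lemma 1(i) therefore gives $D_{k+1}\lesssim\rho_k^4\sqrt n\,\bar\Xi$ after the initial transient. By Lemma 3, $R=1+R'(0)s+o(n^{-1/2})$ for $|s|\le h_1\sqrt n$.

Apply Duhamel's formula to (7), using (21) and Proposition 1(b). At $s=h_1\sqrt n$,
$$Z_{k+1}\,e^{-\lambda\int_0^sR}=\mathsf b_1\rho_k^4Z_k(0)\Big(\int_{\mathbb R}e^{-\lambda R'(0)\varsigma^2/2}\,d\varsigma+O(e^{-ch_1^2}\sqrt n)+o(\sqrt n)\Big), \tag{24}$$
where $|\mathsf b_1|\simeq1$ and $\mathsf b_1$ is independent of $\nu$. The contribution of the complex conjugate of $Z_k$ is $o(\sqrt n)$, because it carries the factor $e^{-2i\lambda_2\varsigma}$.

The Gaussian integral has modulus $\simeq\sqrt n$, so it dominates if $h_1$ is large. The ratio $Z_{k+1}/Z_k(0)$ is thus close to a nonzero number independent of $\nu$. This continues the branch of the logarithm.

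For $s\ge h_1\sqrt n$, the source divided by $|Z_{k+1}|$ is $O(n^{-1/2}e^{-cs^2/n}+\varepsilon^{1/4})$, which has small integral. By Lemma 1(ii), $D_{k+1}\lesssim|Z_{k+1}|$ and $(\log Z_{k+1})'=\lambda R$ up to an error with bounded integral. The whole step changes $\log Z$ by $\lambda\int W_{\max}\,dt+O(k)$. This proves the first two assertions of (23) for $k+1$. The bound on $\|\delta u\|_2$ follows from Step 2.

Finally, split generation $k+2$ off the core. Apply (20) to ring $k+1$ during the last $\sqrt n$ turnovers. The initial bound $Y_{k+1}\le e^{Ck^2}\|\delta u\|_2$ becomes negligible, so $Y_{k+1}\le n^C|Z_{k+1}|$. Then (19) bounds $D_{k+2}$. ∎

## 5. Post-Blowup Dynamics

Ring $K$ breaks up near $t_*$, just before blowup. We now show that this breaks rings $K-1,K-2,\dots$ in turn. For fixed $k$ and large $K$, ring $k$ breaks at a positive time. Put
$$S_k=\lambda_1^{-1}\log(1/\varepsilon_k),\qquad\Gamma_k=\rho_{k+1}^4(\ell_{k+1}/\ell_k)^5 .$$

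**Proposition 5.** *For $k_0\le k\le K$ there are times $t_k$ and real phases $\theta_k$, continuous in $\nu\in\mathcal N_K$, with the following properties. Let $s=\int_{t_k}^tW_k$.*

*(a) For $-S_k\le s\le-C$, we have $\|\zeta_k\|\lesssim|Z_k|$, $\ |\delta X_k|\le\varepsilon^{1/2}\ell_k|Z_k|$, and*
$$Z_k=e^{i\theta_k+\lambda s}\big(1+o(1)+O(e^{\lambda_1s/2})\big).$$

*(b) For $s\le-S_k$, the sum of $e_id_i^{5/2}$ over ring $k$ and the pieces outside it is at most $\varepsilon_k^{1/2}\ell_k^5$.*

*(c) $\theta_K=-(\lambda_2/\lambda_1)\log\nu+O(K^2)$ and $t_K=t_*+O(K^3/A_K)$. For $k<K$, with a sign independent of $\nu$,*
$$\theta_k=\pm\theta_{k+1}+O(k),\qquad\int_{t_{k+1}}^{t_k}W_k\,dt=\lambda_1^{-1}\log(1/\Gamma_k)+O(1).$$

*Proof.* In each case $|Z_k|$ will cross the value $\varepsilon_k$ transversally. We define $t_k$ and $\theta_k$ by requiring that this happen at $s=-S_k$, with $Z_k=e^{i\theta_k+\lambda s}$ there.

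For $k=K$, start from (23). By (20), (21) and Lemma 1(ii),
$$Z_K'/Z_K=\lambda+O(\kappa+|Z_K|^{1/2})$$
until $|Z_K|$ reaches a small constant. This gives (a) and (c), and (20) gives (b). It also gives the bound on $\|\delta u\|_2$ used in §4.1.

Now assume the statement for $k+1$. The ratio $R=R_k(t_{k+1})\ge N/3$ is uniformly admissible. For bounded $K-k$ it equals $R_k(t_*)+o(1)$, and otherwise it is close to $N$.

In the rest of the proof, $s$ is the time of ring $k$ with origin at $t_{k+1}$. We start at the time $s_0\approx-S_{k+1}/R$ at which $|Z_{k+1}|=\varepsilon_{k+1}$, and continue for $O(k)$ turnovers. This is within the range of Proposition 3 for both rings, and $R$ changes only by $O(\kappa k)$.

*Step 1: the other pieces.* By (b), (19) and the a priori bound for the core,
$$D_k(s_0)\le\varepsilon^{1/3}\Gamma_k .$$
Put $\tilde D=\hat D_k+\varepsilon\Gamma_ke^{\gamma(s-s_0)}$. Ring $k+1$ satisfies $e_{k+1}\le n^C\ell_{k+1}^{5/2}$ a priori.

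The pieces outside ring $k$ have total rate below $\gamma W_k/2$. By (18), their difference generates a field $O(\varepsilon^2\tilde D)$ on ring $k$ and inside it.

Ring $k+1$ acts outward as $\delta J\,u_{P_*}$, where $J=I_P$, up to a moment of size $\varepsilon n^C\ell_{k+1}^5$. Use this field in (18). The drivers between the two rings then satisfy
$$e_id_i^{5/2}\lesssim\kappa k\sup_{[s_0,s]}|\delta J|+\varepsilon^{1/3}\ell_{k+1}^5+n^Cd_i^5\tilde D. \tag{25}$$
In particular $U_{k+1}+|\delta X_{k+1}|/\ell_{k+1}\le\varepsilon^{1/2}+n^C\tilde D$.

*Step 2: the signal.* Integrate (22) for ring $k+1$ with $\chi=P$. This gives
$$\delta J=A_{k+1}\rho_{k+1}^4\ell_{k+1}^5\big(\mathsf m(s)+O(\varepsilon^{1/3}+n^C\tilde D)\big).$$
By (a), $|\mathsf m|\lesssim e^{\lambda_1Rs}$ for $s\le0$. For $s\ge0$, $|\mathsf m|\lesssim(1+s)^C$, because $\varpi_{k+1}^\nu$ is bounded in $L^1\cap L^\infty$ and its support grows at most linearly.

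Take any sequence with $k\to\infty$ and $e^{i\theta_{k+1}}\to e^{i\theta}$. Weak limits of $\varpi^\nu_{k+1}$, in its own time centered at $t_{k+1}$, are bounded planar Euler solutions. By (a) and Lemma 2, they equal $\varpi_\theta$. The quadratic form in (22) is weakly continuous, and its logarithmic part is the conserved planar energy. The remaining part equals $\frac32\frac d{ds}\int y_1y_2\varpi_\theta$, with the derivative taken in that time. Hence
$$\mathsf m(s)=\tfrac32\int y_1y_2\,\varpi_{\theta_{k+1}}(Rs)\,dy+o(1),$$
locally uniformly in $s$, and uniformly in $K$ and $\nu$.

*Step 3: the response.* By (25), the drivers change the field $\delta J\,u_{P_*}$ on ring $k$ only by a relatively small amount. The source in the equation for $Z_k$ is therefore
$$\mathsf b_2\Gamma_k\big(\mathsf m(s)+o(1)\big)+O\big(\varepsilon^{1/4}\Gamma_ke^{\gamma(s-s_0)}+\kappa\hat D_k\big).$$
The term $o(1)$ obeys the same bounds in $s$ as $\mathsf m$. By Proposition 1(b) and the choice of $z_*$, $|\mathsf b_2|\simeq1$. Up to $o(1)$, $\mathsf b_2$ and $R$ are independent of $\nu$.

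Since $e^{-\lambda_1s_0}\lesssim\varepsilon^{-3/N}$, the initial value and the last error term are negligible in Duhamel's formula. Lemma 1(i) gives $D_k\lesssim\Gamma_ke^{\lambda_1s}$ as long as this is small. When $\Gamma_ke^{\lambda_1s}\simeq\varepsilon_k$, dominated convergence and (9) give
$$Z_k=\tfrac32\mathsf b_2\Gamma_ke^{\lambda s}\big(a_+(R)e^{i\theta_{k+1}}+a_-(R)e^{-i\theta_{k+1}}+o(1)\big).$$
One of the two terms dominates by a fixed margin, because $R$ is admissible. So the bracket has modulus $\simeq1$ and a continuous argument $\pm\theta_{k+1}+O(1)$. This proves (c).

From this time on the source is $o(|Z_k|)$. Lemma 1(ii) gives the bounds on $\zeta_k$ and $Z_k$ in (a), with constants that do not deteriorate from step to step. Integrating (21) gives $|\delta X_k|/\ell_k\le n^C\Gamma_k+\varepsilon\tilde D$, which completes (a).

Up to the crossing time, (18) and (19) bound the sum in (b) by $n^C(\varepsilon\ell_k^5+\ell_{k+1}^5e^{\gamma(s-s_0)})\le\varepsilon^{1/2}\ell_k^5$. Times before $s_0$ are covered by the induction hypothesis. ∎

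## 6. The non-unique inviscid limit

*Proof of Theorem 1.* The datum and the blowup were obtained in §3.3.

By (5), the family $u^\nu$ is precompact in $C([t_0,T];L^2_{\rm loc})$, and its energy dissipation tends to zero with $\nu$. Its limits are bounded Euler solutions in $L^\infty_tH^1_x$, so they conserve energy. The convergence therefore holds in $C([t_0,T];L^2)$. By weak–strong uniqueness every limit equals $u$ for $t<0$, and by continuity also at $t=0$. This proves (a), and (c) apart from the number of limit points.

Fix $k\ge k_0$ and define
$$\hat t_k=A_k^{-1}\big(\lambda_1^{-1}\log(1/\Gamma_k)-\tfrac12S_k\big)>0 .$$
This time does not depend on $K$ or $\nu$, and it is $O(kN^{-k})$.

Sum the delays in Proposition 5(c). We have $\log(1/\Gamma_k)\le CmS_k$, the ratio $m/N$ is small, and $t_K\to0$. Hence $0<A_kt_{k+1}\le S_k/10$ for all large $K$. So $\hat t_k$ corresponds to $s\in[-0.7S_k,-0.4S_k]$ in Proposition 5(a). Therefore
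$$|Z_k(\hat t_k)|\ge\varepsilon_k,\qquad\arg Z_k(\hat t_k)=\pm(\lambda_2/\lambda_1)\log\nu+O(K^2).$$

Let $\Phi_k(\nu)$ be the same coordinate of $\xi^\nu(\hat t_k)-\xi(\hat t_k)$, computed in the frame (10) of the Euler solution and with a fixed cutoff equal to $1$ on $B_4$. After an integration by parts it has the form stated in (b). By Proposition 5(a), the two frames differ by $|\delta X_k|/(\rho\ell_k)=o(|Z_k|)$. So $\Phi_k=Z_k(1+o(1))$, which proves (b) with $c_*=\lambda_2/\lambda_1$.

Since $\log\nu$ varies by $K^3$ on $\mathcal N_K$, for each angle $\theta$ and all large $K$ there is $\nu\in\mathcal N_K$ with $\Phi_k(\nu)/|\Phi_k(\nu)|=e^{i\theta}$. A subsequence of these solutions converges to an Euler solution on which the observable is nonzero and has argument $\theta$. Different angles give different solutions, which completes (c). ∎

## 7. Discussion

Vanishing viscosity is not a general selection principle for the three-dimensional Euler equations after blowup. The obstruction has the form found in [DM] for a limit cycle: the flow retains a phase proportional to $\log\nu$. Here the rotation comes from the complex growth rate of a vortex instability. The blowup supplies the unbounded amplification, and the outward cascade carries the phase to a fixed scale. All the limits conserve energy, so a dissipation criterion cannot distinguish among them.

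The theorem has limitations. Our datum is $C^1$ with a Dini modulus of continuity, which is enough for classical well-posedness, but we do not obtain a $C^{1,\alpha}$ or smooth datum. Smooth data without swirl do not blow up, so a smooth example would need another geometry. The datum is also tuned at every scale, and we make no claim that the behavior is generic.

Finally, random viscosities tending to zero can produce random continuations here. Given any probability law on the circle, one can choose a random $\nu\in\mathcal N_K$ for which the phase of $\Phi_k$ has that law. Whether a natural class of small noises selects one universal law, as in the finite-dimensional theory of [DMR], is not decided by our argument.
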